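\documentclass[a4paper]{article}
\usepackage{a4,amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Np}{N^{1,p}}
\newcommand{\setm}{\setminus}
\newcommand{\nub}{\bar{\nu}}
\newcommand{\dmu}{\,d\mu}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title{Uniqueness of $p$-harmonic Green functions and of solutions
with measure data on weighted $\R^n$ and metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small {\bf Abstract.}
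Let $X$ be a complete metric space with a doubling measure supporting a
$p$-Poincar\'e inequality, $1<p<\infty$.
Bj\"orn, Bj\"orn, Eriksson-Bique and Zhou proved that $p$-harmonic Green
functions in $X$ are unique under a condition on the volume growth at the
singularity, and Garofalo recently settled the subcritical case in Carnot groups.
We show that the growth condition can be dropped if the moduli of convexity
of the cotangent norms satisfy a Dini-type divergence condition.
This covers weighted $\R^n$ and Cheeger $p$-harmonic functions for all $p$.
We then replace the Dirac measure by an arbitrary finite signed measure and prove
a comparison principle for renormalized solutions of homogeneous, uniformly
monotone equations.
In particular, the Dirichlet problem for $-\Delta_p u=\nu$ in a bounded open
subset of $\R^n$ has only one renormalized solution.
Examples show that the Dini condition is sharp and that strict monotonicity
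alone does not give uniqueness.}

\medskip
\noindent{\small \emph{Key words and phrases}:
comparison principle, Green function, measure data, metric space,
$p$-Laplace equation, renormalized solution, uniform convexity, uniqueness.}

\section{Introduction}

Let $\Om\subset\R^n$ be a bounded domain and consider the problem
\begin{equation}\label{eq-plap}
-\Delta_p u:=-\dvg(|\nabla u|^{p-2}\nabla u)=\nu \quad\text{in }\Om,
\qquad u=0\quad\text{on }\partial\Om .
\end{equation}
When $\nu$ is the Dirac measure $\delta_{x_0}$, the solution is the $p$-harmonic
Green function. For $p\le n$ it has infinite energy, so uniqueness cannot be
proved by testing with the difference of two solutions.

Green functions can also be defined in a metric measure space $(X,d,\mu)$,
see Definition~\ref{def-green}.
Write $B_r=B(x_0,r)$ and
\[
a(r)=\biggl(\frac{r^p}{\mu(B_r)}\biggr)^{1/(p-1)},
\qquad G(r)=\int_r^1 a(\rho)\,\frac{d\rho}{\rho}.
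\]
Bj\"orn--Bj\"orn--Eriksson-Bique--Zhou~\cite[Theorem~1.1]{BBEZ} proved
uniqueness when
\begin{equation}\label{eq-vol}
\limsup_{r\to0}\frac{G(r)}{a(r)}=\infty .
\end{equation}
In an Ahlfors $Q$-regular space this means that $p\ge Q$.
They also constructed a metric on $\R^2$, whose cotangent norms are $\ell^\infty$ norms,
for which uniqueness fails. The case of Cheeger $p$-harmonic functions was left open.

Our first result replaces \eqref{eq-vol} by a convexity condition.
Let $|\cdot|_x$ be the norm on the cotangent space at $x$ which gives the minimal
$p$-weak upper gradient, see Section~\ref{sect-ug}.
For $0<\eps<1$, its modulus of convexity is
\[
\Theta(x,\eps)=\inf\bigl\{1-\tfrac12|\xi+\xi'|_x :
|\xi|_x=|\xi'|_x=1,\ |\xi-\xi'|_x\ge\eps\bigr\}.
\]
Fix some $r_0>0$ and let $\Theta_r(\eps)=\essinf\{\Theta(x,\eps): r<d(x,x_0)<r_0\}$.

\begin{thm}\label{thm-green}
Let $1<p<\infty$ and let $X$ be complete, with a doubling measure $\mu$ supporting a
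$p$-Poincar\'e inequality. Assume that either \eqref{eq-vol} holds or
\begin{equation}\label{eq-dini}
\int_0^{r_0}\Theta_r(\eps)\,\frac{dr}{r}=\infty\quad\text{for every }0<\eps<1 .
\end{equation}
Then every domain $\Om\ni x_0$ has at most one Green function with singularity at $x_0$.
\end{thm}

\begin{remark}
Inner product norms have $\Theta\ge\eps^2/8$. Green functions are therefore
unique, for all $p$ and all bounded or unbounded domains, in $\R^n$ with any
$p$-admissible weight and in all infinitesimally Hilbertian spaces satisfying the
assumptions. The same proof shows that Cheeger--Green functions are always unique.
\end{remark}

The main result of the paper allows arbitrary measures in place of $\delta_{x_0}$.
Let $D$ be the Cheeger differential, which in weighted $\R^n$ is the usual gradient.
Consider
\begin{equation}\label{eq-A}
-\dvg\A(x,Du)=\nu\quad\text{in }\Om,\qquad u=0\quad\text{on }\partial\Om,
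\end{equation}
where $\A$ is measurable in $x$ and continuous in $\xi$. We put
\[
H(\xi,\xi')=(\A(x,\xi)-\A(x,\xi'))\cdot(\xi-\xi')
\]
and assume the following for a.e.\ $x$, with constants independent of $x$:
\begin{enumerate}
\item[(A1)] $\A(x,\xi)\cdot\xi\ge C^{-1}|\xi|^p$ and $|\A(x,\xi)|\le C|\xi|^{p-1}$;
\item[(A2)] $\A(x,t\xi)=t^{p-1}\A(x,\xi)$ for $t>0$;
\item[(A3)] for each $\kappa>0$ there is $c_\kappa>0$ such that
$H(\xi,\xi')\ge c_\kappa(|\xi|+|\xi'|)^p$ whenever $|\xi-\xi'|\ge\kappa(|\xi|+|\xi'|)$.
\end{enumerate}
The weighted and the Cheeger $p$-Laplacians are of this type.
Solutions are taken in the renormalized sense of
Dal Maso--Murat--Orsina--Prignet~\cite{DMOP}, see Definition~\ref{def-ren}.

\begin{thm}\label{thm-comp}
Let $X$ be complete, with a doubling measure $\mu$ supporting a
$p$-Poincar\'e inequality, and let $\Om$ be a bounded open set with
$C_p(X\setm\Om)>0$. Assume \textup{(A1)--(A3)}.
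Let $u$ and $v$ be renormalized solutions of \eqref{eq-A} whose data are finite signed
Borel measures $\nu$ and $\nu'$ on $\Om$. Then
\begin{equation}\label{eq-main}
\int_{\{s<u-v<t\}}H(Du,Dv)\dmu\le(t-s)\,(\nu-\nu')^+(\Om)
\quad\text{for }0\le s<t .
\end{equation}
If $\nu\le\nu'$, then $u\le v$ q.e.
In particular, \eqref{eq-A} has at most one renormalized solution.
\end{thm}

Together with the existence theorem in \cite{DMOP}, this gives the following.

\begin{cor}\label{cor-Rn}
Let $1<p<n$ and let $\Om\subset\R^n$ be bounded and open.
Then \eqref{eq-plap} has exactly one renormalized solution for every finite signed
measure $\nu$.
\end{cor}

The convexity assumptions in both theorems are needed, as we show in Example~\ref{ex}.

\begin{thm}\label{thm-non}
Let $n\ge2$, $\alpha\ge0$, $1<p<n+\alpha$ and $d\mu=|x|^\alpha\,dx$ on $\R^n$.
Let $\kappa:(0,1]\to(0,\frac12]$ be a nondecreasing $C^1$ function such that
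\[
\lim_{r\to0}\frac{r\kappa'(r)}{\kappa(r)}=0
\quad\text{and}\quad \int_0^1\kappa(r)\,\frac{dr}{r}<\infty .
\]
Then there is a metric on $\R^n$, biLipschitz equivalent to the Euclidean one, such that
$\Theta(x,\eps)\ge\kappa(|x|)\eps^2/8$ for $0<|x|\le1$ and the unit ball has uncountably
many Green functions with singularity at $0$.

All of them are renormalized solutions of \eqref{eq-A} with $\nu=\delta_0$, for one and the
same operator $\A$ which satisfies \textup{(A1)}, \textup{(A2)} and $H(\xi,\xi')>0$ for $\xi\ne\xi'$.
\end{thm}

For Green functions in unweighted $\R^n$, uniqueness is due to
Kichenassamy--V\'eron~\cite{KV}. The conformal case was treated by
Holopainen~\cite{Ho} on manifolds and by Bonk--Capogna--Zhou~\cite{BCZ} in Ahlfors regular
spaces.
Besides \cite{BBEZ}, the work closest to ours is the recent paper by Garofalo~\cite{Ga}.
Under (A1)--(A3), he proves uniqueness of the global fundamental solution in Carnot
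groups for $1<p<Q$. He tests the equations for $u$ and $v$ with $u/v$ and $(u/v)^p/p$,
a device related to the inequality of D\'\i az--Sa\'a~\cite{DS}.
Lemma~\ref{lem-quot} below is his estimate, extended to nonsmooth norms. For uniformly convex
norms, Theorem~\ref{thm-green} should thus be seen as a metric space version of his result.
Theorem~\ref{thm-non} shows that uniform monotonicity in \cite{Ga} cannot be relaxed to
strict monotonicity in the Dirichlet problem.

For general measures, uniqueness is known when $\nu$ does not charge sets of zero
capacity (Boccardo--Gallou\"et--Orsina~\cite{BGO}), when $p=n$
(Greco--Iwaniec--Sbordone~\cite{GIS}), and for linear equations, by duality.
It also holds if one knows beforehand that $u-v$ is bounded, or bounded on one side near the
singular set (\cite{DMOP} and Guib\'e~\cite{Gu}).
The general problem is recorded as open in \cite{Gu} and in Kilpel\"ainen~\cite{Ki}, and as
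far as we know Corollary~\ref{cor-Rn} is new.
For the full class of strictly monotone operators considered in \cite{DMOP},
Theorem~\ref{thm-non} with $\alpha=0$ answers the problem in the negative.
We do not know whether the homogeneity (A2) can be omitted from Theorem~\ref{thm-comp},
and we do not discuss existence in metric spaces.

The proof of Theorem~\ref{thm-comp} also starts from a quotient of the two solutions.
There is now no isolated pole, and the solutions may change sign and need not be comparable.
Testing leaves a defect measure on the singular set of the data.
We estimate its density by finding, through a stopping time argument, small balls on which
the quotient is almost constant. No regularity theory is used.

Sections~\ref{sect-ug} and~\ref{sect-def} collect definitions and known results.
Theorems~\ref{thm-green}, \ref{thm-comp} and~\ref{thm-non} are proved in
Sections~\ref{sect-green}, \ref{sect-comp} and~\ref{sect-non}, respectively.

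\section{Upper gradients and differentials}\label{sect-ug}

\emph{From now on, $1<p<\infty$ and $X$ is a complete metric space with more than one point.
It carries a doubling measure $\mu$, positive and finite on balls, which supports a
$p$-Poincar\'e inequality.}

\medskip

We follow the monographs \cite{BB} and~\cite{HKST}.
Thus $g_f$ is the minimal $p$-weak upper gradient of $f$, $\Np$ is the Newtonian space, and
$\Np_0(\Om)$ consists of the functions in $\Np(X)$ that vanish outside $\Om$.
The Sobolev and condenser capacities are $C_p$ and $\operatorname{cap}_p$, and q.e.\ means outside a
set with $C_p=0$. Newtonian functions that agree a.e.\ agree q.e.

Let $f_B$ denote the mean of $f$ over $B$. By \cite[Section~4.4]{BB}, there are $p^*>p$ and $\la\ge1$
such that for all balls $B$ of radius $r$,
\begin{equation}\label{eq-PI}
\biggl(\frac1{\mu(B)}\int_B|f-f_B|^{p^*}\dmu\biggr)^{1/p^*}
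\lesssim r\biggl(\frac1{\mu(B)}\int_{\la B}g_f^p\dmu\biggr)^{1/p}.
\end{equation}
If $\Om$ is bounded and $C_p(X\setm\Om)>0$, then by \cite[Corollary~5.54]{BB},
\begin{equation}\label{eq-Fr}
\|f\|_{L^p(\Om)}\lesssim\|g_f\|_{L^p(\Om)}\quad\text{for }f\in\Np_0(\Om).
\end{equation}

By Cheeger~\cite{Ch} (see also \cite[Chapter~13]{HKST}), there are a measurable field of normed
spaces $(T_x^*X,|\cdot|_x)$ of bounded finite dimension and a linear operator $D$ such that
\[
|Df(x)|_x=g_f(x)\quad\text{a.e., for all }f\in\Np_{\rm loc}.
\]
It obeys the product and chain rules, and $Df=0$ a.e.\ on every level set of $f$.
We write $|\cdot|$ both for $|\cdot|_x$ and for its dual norm, and a dot for the duality pairing.
The operator $\A(x,\cdot)$ maps $T^*_xX$ into its dual.
The Cheeger $p$-energy is obtained by replacing $|\cdot|_x$ with a uniformly comparable inner
product norm. The results quoted below remain valid for it, see \cite[Section~1]{BBglobal}.

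Finally, we let
\[
T_k(t)=\max\{-k,\min\{t,k\}\}\quad\text{and}\quad \zeta(t)=\min\{1,(2-t)_+\}.
\]

\section{Green functions and renormalized solutions}\label{sect-def}

A function is \emph{$p$-harmonic} if it is a continuous local minimizer of $\int g_u^p\dmu$.
For superharmonic functions and Perron solutions, see \cite[Definitions~3.1 and~4.3]{BBEZ}.
About Perron solutions we only use that they are monotone and positively homogeneous in
the boundary data.

\begin{deff}[\cite{BBglobal}, \cite{BBL}]\label{def-green}
Let $\Om\ni x_0$ be a domain. A superharmonic function $u:\Om\to(0,\infty]$ is a
\emph{singular function} with singularity at $x_0$ if
\begin{enumerate}
\item[(i)] $u$ is $p$-harmonic in $\Om\setm\{x_0\}$, $u(x_0)=\sup u$ and $\inf u=0$;
\item[(ii)] whenever $B_r\Subset\Om$, $u$ is the Perron solution in $\Om\setm\overline{B}_r$ with data
$u$ on $\partial B_r$ and $0$ on $\partial\Om$ and at infinity.
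\end{enumerate}
It is a \emph{Green function} if moreover
$\operatorname{cap}_p(\{u\ge t\},\Om)=t^{1-p}$ for $0<t<u(x_0)$.
\end{deff}

We need the following known facts.
\begin{enumerate}
\item[(G1)] Exactly one multiple of a singular function is a Green function. Green functions
satisfy $\int_{\{s<u<t\}}g_u^p\dmu=t-s$ for $0\le s<t\le u(x_0)$, see \cite[Theorem~1.2]{BBglobal}.
\item[(G2)] If $C_p(\{x_0\})>0$, then the Green function is unique. Otherwise
$u(x)\to u(x_0)=\infty$ as $x\to x_0$, and $u(x)\simeq G(d(x,x_0))$ near $x_0$.
See \cite[Corollary~10.3 and Lemma~9.5]{BBglobal} and \cite[Theorem~1.3]{BBLint}.
\item[(G3)] There are $C,\gamma>0$ such that $\sup_{\kappa B}u\le(1+C\kappa^\gamma)\inf_{\kappa B}u$ for
all small $\kappa>0$ and all $u\ge0$ that are $p$-harmonic in the ball $B$, see \cite[Proposition~3.3]{BBEZ}.
\end{enumerate}

A finite signed measure splits uniquely as $\nu=\nu_0+\nu_s$, where $\nu_0$ vanishes on sets of
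zero capacity and $\nu_s$ is concentrated on a Borel set of zero capacity.
If $u$ is finite a.e.\ and $T_ku\in\Np_0(\Om)$ for all $k>0$, we let $Du=DT_ku$ in $\{|u|<k\}$.

\begin{deff}\label{def-ren}
Such a function $u$ is a \emph{renormalized solution} of \eqref{eq-A} if $|Du|^{p-1}\in L^1(\Om)$ and
\begin{equation}\label{eq-ren}
\int_\Om\A(x,Du)\cdot D\varphi\dmu
=\int_\Om\varphi\,d\nu_0+\int_\Om\varphi_1\,d\nu_s^+-\int_\Om\varphi_2\,d\nu_s^-
\end{equation}
whenever $\varphi\in\Np_0(\Om)$ is bounded, $\varphi_1$ and $\varphi_2$ are Lipschitz and, for some $k$,
$\varphi=\varphi_1$ a.e.\ in $\{u>k\}$ and $\varphi=\varphi_2$ a.e.\ in $\{u<-k\}$.
\end{deff}

In $\R^n$, the definition in \cite{DMOP} (also reproduced in \cite[Section~2]{Gu}) asks for more.
It requires $|\nabla u|^{p-1}\in L^q$ for all $q<n/(n-1)$ and allows bounded
$\varphi_1,\varphi_2\in W^{1,r}$ with $r>n$. Theorem~\ref{thm-comp} therefore applies to those solutions.

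Let $\eta\ge0$ be Lipschitz and $\sigma=\A(x,Du)$. The choice $\varphi=\eta T_k(u)/k$ gives
\[
\frac1k\int_{\{|u|<k\}}\eta\,\sigma\cdot Du\dmu
=\int\eta\,d|\nu_s|+\int\eta\frac{T_ku}{k}\,d\nu_0-\int\frac{T_ku}{k}\,\sigma\cdot D\eta\dmu .
\]
For $\eta=1$ the right-hand side is at most $|\nu|(\Om)$. By \eqref{eq-Fr}, $T_k(u)/k\to0$ in $\Np(X)$,
so $u$ is finite q.e. Using dominated convergence, we conclude that
\begin{equation}\label{eq-basic}
\int_{\{|u|<k\}}|Du|^p\dmu\lesssim k,\qquad
\limsup_{k\to\infty}\frac1k\int_{\{|u|<k\}}\eta|Du|^p\dmu\lesssim\int\eta\,d|\nu_s| .
\end{equation}

\section{Uniqueness of Green functions}\label{sect-green}

Let $u$ and $v$ be Green functions in $\Om$ with singularity at $x_0$.
By (G2), we may assume that $C_p(\{x_0\})=0$. Fix $R<\min\{r_0,\frac14\}$ such that $B_{2R}\Subset\Om$ and
$u\simeq v\simeq G(d(\cdot,x_0))$ in $B_{2R}\setm\{x_0\}$. In this set, let
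\[
q=\frac uv\simeq1,\qquad g=\max\{|Du|,q|Dv|\},\qquad\text{so that}\quad
|Dq|=\frac{|Du-qDv|}{v}\lesssim\frac gu .
\]
By (G1), $\int_{B_{2R}\cap\{u<k\}}g^p\dmu\lesssim k$. Summation over dyadic levels of $u$ yields
\begin{equation}\label{eq-tail}
\int_{B_r}|Dq|^p\dmu\lesssim\int_{B_r}\frac{g^p}{u^p}\dmu\lesssim G(r)^{1-p},\qquad 0<r\le R.
\end{equation}
Since $p$-almost every curve avoids $x_0$, it follows that $q\in\Np(B_R)$.

\begin{lem}\label{lem-red}
If\/ $\liminf_{r\to0}a(r)^{p-1}\int_{B_r}|Dq|^p\dmu=0$, then $u=v$.
\end{lem}

\begin{proof}
By \eqref{eq-PI}, there are $r_j\to0$ and a constant $c>0$ such that the mean of $|q-c|$ over
$B_{2r_j}$ tends to $0$. If $d(y,x_0)=r_j$, then by (G3) the oscillation of $q$ in $B(y,\kappa r_j)$ is
$O(\kappa^\gamma)$. Moreover, $\mu(B_{2r_j})\le C_\kappa\,\mu(B(y,\kappa r_j))$.
Hence $\sup_{\partial B_{r_j}}|q-c|\to0$.
Given $0<\eps<c$, Definition~\ref{def-green}\,(ii) now shows that
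$(c-\eps)v\le u\le(c+\eps)v$ in $\Om\setm\overline{B}_{r_j}$ for large $j$.
Thus $u=cv$, and $c=1$ by (G1).
\end{proof}

\begin{lem}\label{lem-quot}
Let $0<\eps<1$ and $A_\eps=\{x\in B_R:|Du-qDv|>2\eps g\}$. Then
\[
\int_{A_\eps}\Theta(x,\eps)\frac{g^p}{u}\dmu<\infty .
\]
\end{lem}

\begin{proof}
Say that $\sigma$ is dual to $\xi$ if $\sigma\cdot\xi=|\xi|^p$ and $|\sigma|=|\xi|^{p-1}$.
Let $\sigma$ and $\sigma'$ be dual to $\xi$ and $\xi'$, where $|\xi|=1\ge b=|\xi'|$. Then
\[
(\sigma-\sigma')\cdot(\xi-\xi')\ge(1-b)(1-b^{p-1})+(b-\sigma\cdot\xi'),
\]
and both terms on the right are nonnegative. Suppose that $|\xi-\xi'|>2\eps$.
If $b\le1-\eps$, the first term is bounded below in terms of $\eps$ and $p$.
Otherwise $|\xi-\xi'/b|\ge\eps$, so $1+\sigma\cdot\xi'/b\le2-2\Theta(x,\eps)$, and the second term is at least
$2(1-\eps)\Theta(x,\eps)$. By homogeneity and symmetry,
\begin{equation}\label{eq-mono}
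(\sigma-\sigma')\cdot(\xi-\xi')\ge c(\eps,p)\,\Theta(x,\eps)\max\{|\xi|,|\xi'|\}^p
\end{equation}
for all $\xi$ and $\xi'$ with $|\xi-\xi'|>2\eps\max\{|\xi|,|\xi'|\}$.

Let $\eta=\eta_0\,\zeta(u/k)$, where $k\ge1$ and $\eta_0$ is a Lipschitz cutoff function which equals $1$ in $B_R$
and has compact support in $B_{2R}$.
Then $\eta$ has compact support in some $U=B_{2R}\setm\overline{B}_\rho$, and
$\int g^{p-1}|D\eta|\dmu\le C$ with $C$ independent of $k$.

Since $u$ is $p$-harmonic, the distance in $L^p(U)$ from $Du$ to $\{D\varphi:\varphi\in\Np_0(U)\}$ equals
$\|Du\|_{L^p(U)}$. The Hahn--Banach theorem and the equality case of H\"older's inequality
provide a field $\sigma$, dual to $Du$ a.e., such that $\int\sigma\cdot D\varphi\dmu=0$ for all $\varphi\in\Np_0(U)$.
Let $\tau$ be such a field for $v$. As in \cite{Ga}, we test $\sigma$ with $\eta q$ and $\tau$ with $\eta q^p/p$.
This gives
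\[
\int\frac{\eta}{v}(\sigma-q^{p-1}\tau)\cdot(Du-qDv)\dmu
=-\int\Bigl(q\sigma-\frac{q^p}{p}\tau\Bigr)\cdot D\eta\dmu\lesssim1 .
\]
As $q^{p-1}\tau$ is dual to $qDv$, the left-hand integrand is nonnegative.
Now apply \eqref{eq-mono} and let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-green}]
If \eqref{eq-vol} holds, then \eqref{eq-tail} and Lemma~\ref{lem-red} give $u=v$, which recovers
\cite[Theorem~1.1]{BBEZ}.
Otherwise, $G(r)\lesssim a(r)=-rG'(r)$ for a.e.\ small $r$. So there is $c>0$ such that
$G(\kappa r)\ge\kappa^{-c}G(r)$ for small $r$ and all $0<\kappa<1$.
Also $a(r)\lesssim G(r)$, by doubling.
Fix $\eps$ and $\kappa<\frac12$, and put
\[
I(r)=\int_{A_\eps\cap\{\kappa r<d(\cdot,x_0)<r\}}\frac{g^p}{u}\dmu .
\]
Using \eqref{eq-tail} in $B_r\setm A_\eps$ and in $B_{2\kappa r}$, and $G(r)\lesssim u$ in the rest of $B_r$, we get
\[
a(r)^{p-1}\int_{B_r}|Dq|^p\dmu\lesssim\eps^p+\kappa^{c(p-1)}+I(r).
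\]
By Fubini's theorem and Lemma~\ref{lem-quot},
\[
\int_0^R\Theta_{\kappa r}(\eps)I(r)\,\frac{dr}{r}
\le\log\frac1\kappa\int_{A_\eps}\Theta(x,\eps)\frac{g^p}{u}\dmu<\infty .
\]
Hence \eqref{eq-dini} forces $\liminf_{r\to0}I(r)=0$.
Since $\eps$ and $\kappa$ were arbitrary, Lemma~\ref{lem-red} applies.
\end{proof}

\section{Comparison of renormalized solutions}\label{sect-comp}

\emph{In this section the assumptions of Theorem~\ref{thm-comp} are in force.}

\medskip

By (A2), we may multiply $u$ and $v$ by a common positive constant. It is thus enough to prove
\eqref{eq-main} for $s=b-1$ and $t=b+1$, where $b\ge1$. Write
\[
\sigma=\A(x,Du),\quad\tau=\A(x,Dv),\quad g=|Du|+|Dv|,\quad w=1+\max\{|u|,|v|\}
\]
and $\nub=|\nu|+|\nu'|$. Then $|Dw|\le g$, and by \eqref{eq-basic},
\begin{equation}\label{eq-w}
\int_{\{w<k\}}g^p\dmu\lesssim k,\qquad
\limsup_{k\to\infty}\frac1k\int_{\{w<k\}}\eta g^p\dmu\lesssim\int\eta\,d\nub_s
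\end{equation}
for Lipschitz $\eta\ge0$. In particular, $\zeta(w/k)\to1$ q.e.\ and $D\zeta(w/k)\to0$ in $L^p$.
Consequently, a bounded locally Lipschitz function of $(u,v)$ is Newtonian as soon as its
differential belongs to $L^p$.

For $0<\eps\le\frac12$, define
\begin{gather*}
h=\frac{u-v-b}{1+\eps|v|},\qquad \Phi=1+T_1h,\qquad
\Psi_\pm=\int_{-1}^{T_1h}(1\pm\eps z)^{p-1}\,dz,\\
\Psi=\tfrac12(1+T_1v)\Psi_++\tfrac12(1-T_1v)\Psi_- .
\end{gather*}
Both $\Phi$ and $\Psi$ vanish when $u=v=0$. Moreover,
\begin{equation}\label{eq-C0}
0\le\Phi\le2\quad\text{and}\quad|\Phi-\Psi|\le C_0\eps,\qquad\text{where }C_0=C_0(p).
\end{equation}
Let $W=\{|h|<1\}$ and $W_0=W\cap\{|v|<1\}$, and note that $w\le b+4$ in $W_0$.
Outside $W$ we have $\Psi_+=\Psi_-$ and $D\Phi=D\Psi=0$ a.e. In $W$,
\[
D\Phi=\frac{Du-qDv}{1+\eps|v|},\qquad\text{where }q=1+\eps h\sgn v\in[\tfrac12,\tfrac32].
\]
The difference $D\Psi-q^{p-1}D\Phi$ vanishes a.e.\ in $W\setm W_0$ and is $O(\eps g)$ in $W_0$.
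It therefore follows from (A2) that
\begin{equation}\label{eq-ER}
\sigma\cdot D\Phi-\tau\cdot D\Psi=E+R,\qquad
E=\frac{H(Du,qDv)}{1+\eps|v|}\mathbf{1}_W\ge0,\qquad |R|\le C\eps g^p\mathbf{1}_{W_0},
\end{equation}
with $C$ independent of $\eps$.
We now keep $\eps$ fixed. Implicit constants may depend on $\eps$, $b$, the solutions and the data.

\begin{lem}\label{lem-id}
We have $E\in L^1(\Om)$, and there is a bounded Borel function $\vartheta$ such that for all
Lipschitz $\eta$,
\begin{equation}\label{eq-id}
\int(\Phi\sigma-\Psi\tau)\cdot D\eta\dmu+\int\eta(E+R)\dmu
-\int\eta\Phi\,d\nu_0+\int\eta\Psi\,d\nu_0'=\int\eta\vartheta\,d\nub_s .
\end{equation}
\end{lem}

\begin{proof}
Let $\zeta_k=\zeta(w/k)$. Test the equation for $u$ with $\eta\Phi\zeta_k$ and the equation for $v$ with
$\eta\Psi\zeta_k$. These functions lie in $\Np_0(\Om)$ and vanish where $w\ge2k$.
After subtraction, we find that the left-hand side of \eqref{eq-id}, with the factor $\zeta_k$ inserted
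in each integral, equals
\[
-\int\eta(\Phi\sigma-\Psi\tau)\cdot D\zeta_k\dmu
=O\biggl(\frac1k\int_{\{w<2k\}}|\eta|g^p\dmu\biggr).
\]
For $\eta=1$, monotone convergence and \eqref{eq-w} show that $E\in L^1(\Om)$.
For general $\eta$, dominated convergence and \eqref{eq-w} then show that the left-hand side of
\eqref{eq-id} is $O(\int|\eta|\,d\nub_s)$. It thus extends to a bounded linear functional on $L^1(\nub_s)$.
\end{proof}

The next three lemmas will be used to bound $\vartheta$.
Fix $0<\beta<p-1$ so small that
\[
p_1:=\frac{(p-1)(1+\beta)}{\alpha}<p^*,\qquad\text{where }\alpha=\frac{p-1-\beta}{p}.
\]
Let $\omega(t)=t^{-1/2}$ for $0<t\le1$ and $\omega(t)=t^{-1-\beta}$ for $t\ge1$. For $k=1,2,\dots$, put
\[
d\gamma_k=\frac1k\,\omega\Bigl(\frac wk\Bigr)g^p\dmu|_\Om
\quad\text{and}\quad V_k=\max\Bigl\{1,\frac wk\Bigr\}^\alpha .
\]
Splitting into dyadic levels of $w/k$ and using \eqref{eq-w}, we see that
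\begin{equation}\label{eq-V}
\sup_k\gamma_k(\Om)<\infty .\qquad\text{Also}\qquad |DV_k|^p\dmu\le k^{1-p}\,d\gamma_k ,
\end{equation}
so $V_k\in\Np(\Om)$, by \eqref{eq-Fr} applied to truncations of $V_k-1$.

Let $K\subset\Om$ be a compact set with $C_p(K)=0<\nub(K)$, and define
\[
m=\nub|_K,\qquad
\Lambda=\nub|_{\Om\setm K}+\gamma_1+(1+E+|DT_1u|^p+|DT_1v|^p)\,\mu|_\Om .
\]
Then $\Lambda$ is a finite measure and $\Lambda(K)=0$. It dominates $\nub_0$ and, up to a constant,
$g^p\mathbf{1}_{W_0}\,\mu$.
Given a ball $B$ of radius $r$ and an integer $k\ge1$, we write
\[
B^*=4\la^2B\quad\text{and}\quad S=k^{1-p}r^p\,m(B).
\]

\begin{lem}\label{lem-balls}
There are $x\in K$, a constant $M$, radii $r_n\to0$ and integers $k_n\ge1$ such that the following
hold with $B=B(x,r_n)$ and $k=k_n$\textup{:}
\begin{enumerate}
\item[\textup{(a)}] $m(B)>0$ and $\Lambda(B^*)/m(B)\to0$ as $n\to\infty$\textup{;}
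\item[\textup{(b)}] $\gamma_k(B^*)\le Mm(B)$\textup{;}
\item[\textup{(c)}] $S\le M\mu(B)$ and $(V_k)_{2B}\le M$\textup{;}
\item[\textup{(d)}] $\mu(4\la B\cap\{w<k\})\le MS$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Gamma=20\la^2$ and choose $\rho_0>0$ with $2\Gamma\rho_0<\operatorname{dist}(K,X\setm\Om)$.
If $\gamma$ is a finite measure and $t>0$, then by the $5$-covering lemma the set
\[
\{x\in K:\gamma(B(x,r))>t\,m(B(x,5r))\text{ for some }r\le\rho_0\}
\]
is contained in an open set of $m$-measure at most $\gamma(X)/t$.
Applying this to the restrictions of $\Lambda$ to shrinking neighbourhoods of $K$, we obtain
\begin{equation}\label{eq-dens}
\lim_{r\to0}\frac{\Lambda(B(x,r))}{m(B(x,5r))}=0
\end{equation}
for $m$-a.e.\ $x$. Applying it to $\gamma_k$, we find $M_0$ such that for each $k$,
\begin{equation}\label{eq-max}
\gamma_k(B(x,r))\le M_0\,m(B(x,5r))\quad\text{for all }r\le\rho_0
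\end{equation}
holds on a set of $m$-measure at least $m(K)/2$.
We can therefore fix $x\in\operatorname{supp}m$ which satisfies \eqref{eq-dens}, and \eqref{eq-max} for infinitely
many $k$.

Let $\rho_j=\Gamma^{-j}\rho_0$, $B^j=B(x,\rho_j)$ and
\[
s_j=\frac{\rho_j^p\,m(B^j)}{\mu(B^j)},\qquad Y_j=(w^\alpha)_{2B^j}.
\]
The doubling property gives $s_{j+1}\lesssim s_j$. As $\mu\le\Lambda$ in $\Om$, \eqref{eq-dens} gives $s_j\gtrsim\rho_j^p$.
Call $j\ge1$ \emph{good} if $s_j\ge\Gamma^{-2p}s_{j-1}$.
The lower bound on $s_j$ shows that there are infinitely many good indices.
For these,
\[
m(5(B^j)^*)=m(B^{j-1})\lesssim m(B^j).
\]
Thus (a) holds along every sequence of good indices tending to $\infty$.

If $\sup_j(Y_j+s_j)<\infty$, we take $k_n=1$ and let $r_n$ run through the $\rho_j$ with $j$ good.
Then (b) holds because $\gamma_1\le\Lambda$, (c) is immediate, and the set in (d) is empty.

Otherwise, consider a large $k$ satisfying \eqref{eq-max}. Let $J$ be the first index with
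\[
Y_J\ge3k^\alpha\quad\text{or}\quad s_J\ge k^{p-1},
\]
and let $i$ be the last good index with $i\le J$. Then $i\to\infty$ as $k\to\infty$.
We claim that $B=B^i$ satisfies (b)--(d) with $M$ independent of $k$.
Part (b) follows from \eqref{eq-max}, since $i$ is good.

Put $y_j=(V_k)_{2B^j}$, so that $k^{-\alpha}Y_j\le y_j\le1+k^{-\alpha}Y_j$.
By \eqref{eq-PI}, \eqref{eq-V} and \eqref{eq-max},
\begin{equation}\label{eq-step}
|y_{j+1}-y_j|\lesssim(k^{1-p}s_{j-1})^{1/p},\qquad j\ge1 .
\end{equation}
For $j<J$ we have $s_j<k^{p-1}$ and $y_j<4$. Hence $s_i\lesssim s_{i-1}<k^{p-1}$, and $y_i\lesssim1$ by
\eqref{eq-step}. Since $S=k^{1-p}s_i\,\mu(B)$, this is (c).

For (d), note that $s_{i-1}\lesssim s_i$ and that $s_j\le s_{j-1}/2$ for $i<j\le J$.
Summing \eqref{eq-step} gives
\[
|y_J-y_i|\le C_1(k^{1-p}s_i)^{1/p}
\]
for some $C_1\ge1$ independent of $k$.
If the right-hand side is at least $1$, then $S\gtrsim\mu(B)$ and (d) follows by doubling.
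If not, then $s_J\le s_i<k^{p-1}$, so $y_J\ge3$ and $y_i\ge2$.
As $V_k=1$ in $\{w<k\}$, we then get from \eqref{eq-PI}, \eqref{eq-V} and (b) that
\[
\mu(4\la B\cap\{w<k\})\le\int_{4\la B}|V_k-y_i|^p\dmu
\lesssim\rho_i^p\int_{B^*}|DV_k|^p\dmu\lesssim S .\qedhere
\]
\end{proof}

From now on, $r=r_n$, $B=B(x,r_n)$ and $k=k_n$ are as in Lemma~\ref{lem-balls}.
Implicit constants may depend on $M$ but not on $n$, and $o(1)$ refers to $n\to\infty$.
The following is a variant of Moser's logarithmic estimate.

\begin{lem}\label{lem-log}
For all $\ell>0$, with a constant independent of $\ell$,
\[
\int_{2\la B\cap\{w<k/2\}}\frac{g^p}{(\ell+w)^p}\dmu\lesssim r^{-p}S+\ell^{1-p}\Lambda(B^*).
\]
\end{lem}

\begin{proof}
Let $\varphi=\eta\,\zeta(2w/k)$, where $0\le\eta\le1$ is $1/r$-Lipschitz, equals $1$ in $2\la B$ and vanishes outside
$4\la B$. By Lemma~\ref{lem-balls}\,(b) and (d),
\[
\int|D\varphi|^p\dmu\lesssim r^{-p}\mu(4\la B\cap\{w<k\})+k^{1-p}\gamma_k(B^*)\lesssim r^{-p}S .
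\]
Let $\psi(t)=T_1(t)(1+\ell+|t|)^{1-p}$. Then $\psi'(t)=(1-p)(1+\ell+|t|)^{-p}$ for $|t|>1$, and
$|\psi'(t)|\lesssim\ell^{1-p}$ for $|t|<1$.
The function $\varphi^p\psi(u)$ vanishes where $|u|\ge k$, so only $\nu_0$ appears when it is used in
\eqref{eq-ren}. By (A1) and Young's inequality,
\[
\int\frac{\varphi^p|Du|^p}{(1+\ell+|u|)^p}\dmu
\lesssim\int|D\varphi|^p\dmu+\ell^{1-p}\biggl(|\nu_0|(B^*)+\int_{B^*}|DT_1u|^p\dmu\biggr).
\]
Since $1+\ell+|u|\le\ell+w$, adding the same estimate for $v$ finishes the proof.
\end{proof}

\begin{lem}\label{lem-const}
Let $\theta>0$. For every sufficiently large $n$ there are numbers $c\in[0,2]$ and $c'$ such that
$|c-c'|\le C_0\eps$ and
\[
\frac1r\int_{2B}(|\Phi-c|+|\Psi-c'|)g^{p-1}\dmu\le\theta\,m(B).
\]
\end{lem}

\begin{proof}
Let $N,L\ge2$ be large numbers, independent of $n$, with $N^\alpha\ge2M$.
Implicit constants do not depend on them. Put
\[
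\ell=\frac{k}{NL}\quad\text{and}\quad\chi=\min\biggl\{1,\frac{(\log(w/\ell))_+}{\log L}\biggr\}.
\]
Then $\chi=0$ where $w\le\ell$, and $\chi=1$ where $w\ge k/N$.
Lemma~\ref{lem-log} and Lemma~\ref{lem-balls}\,(a) give
\begin{equation}\label{eq-chi}
r^p\int_{2\la B}|D\chi|^p\dmu\lesssim\frac{1+o(1)}{(\log L)^{p}}\,S .
\end{equation}

Next, (A3) implies that $|\xi-\xi'|^p\le\kappa^p(|\xi|+|\xi'|)^p+H(\xi,\xi')/c_\kappa$ for every $\kappa>0$.
In $W$ we have $w\lesssim1+\eps|v|$ and $|D\Psi|\lesssim|D\Phi|+g\mathbf{1}_{W_0}$. Hence
\[
(|D\Phi|^p+|D\Psi|^p)\dmu\lesssim\kappa^p\frac{g^p}{w^p}\dmu+C_\kappa w^{1-p}\,d\Lambda .
\]
In $\{w>\ell\}$, the right-hand side is at most $C_{N,L}k^{1-p}(\kappa^p\,d\gamma_k+C_\kappa\,d\Lambda)$.
As $\kappa$ is arbitrary, Lemma~\ref{lem-balls}\,(a) and (b) show that for fixed $N$ and $L$,
\begin{equation}\label{eq-Phi}
r^p\int_{2\la B\cap\{w>\ell\}}(|D\Phi|^p+|D\Psi|^p)\dmu=o(1)\,S .
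\end{equation}

Let $c$ and $c'$ be the means of $\Phi$ and $\Psi$ over $2B$ with respect to $\chi\dmu$, or $c=c'=0$ if
$\chi=0$ a.e.\ in $2B$. By \eqref{eq-C0}, $0\le c\le2$ and $|c-c'|\le C_0\eps$.
The function $F=|\Phi-c|+|\Psi-c'|$ satisfies $F\lesssim1$.
Both $\chi(\Phi-c)$ and $\chi(\Psi-c')$ have mean zero over $2B$, so \eqref{eq-PI}, \eqref{eq-chi} and
\eqref{eq-Phi} yield
\begin{equation}\label{eq-F}
\int_{2B\cap\{w\ge k/N\}}F^p\dmu\lesssim((\log L)^{-p}+o(1))\,S .
\end{equation}

We now estimate $I=\int_{2B}F^p\omega(w/k)^{1-p}\dmu$ in three parts.
By Lemma~\ref{lem-balls}\,(d), the set $\{w<k/N\}$ contributes $O(N^{-(p-1)/2}S)$.
In $\{k/N\le w\le Nk\}$ we use \eqref{eq-F} and $\omega(w/k)^{1-p}\le N^{\alpha p_1}$.
In $\{w>Nk\}$ we have $\omega(w/k)^{1-p}=V_k^{p_1}$ and $V_k>N^\alpha\ge2(V_k)_{2B}$.
The contribution from this last set is therefore at most a constant times
\[
N^{-\alpha(p^*-p_1)}\int_{2B}|V_k-(V_k)_{2B}|^{p^*}\dmu
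\lesssim N^{-\alpha(p^*-p_1)}\mu(B)\biggl(\frac{S}{\mu(B)}\biggr)^{p^*/p}
\lesssim N^{-\alpha(p^*-p_1)}S,
\]
by \eqref{eq-PI}, \eqref{eq-V} and Lemma~\ref{lem-balls}\,(b) and (c). Altogether,
\[
\frac IS\lesssim N^{-(p-1)/2}+N^{-\alpha(p^*-p_1)}+N^{\alpha p_1}((\log L)^{-p}+o(1)).
\]
This becomes arbitrarily small if we choose first $N$, then $L$ and finally $n$ large.
H\"older's inequality and Lemma~\ref{lem-balls}\,(b) complete the proof, since
\[
\frac1r\int_{2B}Fg^{p-1}\dmu\le\frac1r(k\gamma_k(2B))^{1-1/p}I^{1/p}
\lesssim\Bigl(\frac IS\Bigr)^{1/p}m(B).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-comp}]
Write $(\nu_s-\nu_s')^+=f\nub_s$. We first show that
\begin{equation}\label{eq-theta}
\vartheta\le2f+C_0\eps\quad\nub_s\text{-a.e.}
\end{equation}
If this fails, then there are $\theta_0>0$ and a compact set $K\subset\Om$ such that $C_p(K)=0<\nub(K)$ and
$\vartheta\ge2f+C_0\eps+\theta_0$ on $K$.
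Apply Lemmas~\ref{lem-balls} and~\ref{lem-const} to this $K$, with $\theta>0$ to be chosen.
Let $0\le\eta\le1$ be $1/r$-Lipschitz, equal to $1$ in $B$ and zero outside $2B$.
Using $\eta$ in the equations for $u$ and $v$, we get
\[
\int(c\sigma-c'\tau)\cdot D\eta\dmu=\int\eta\,d(c\nu-c'\nu')
\le\int\eta(2f+C_0\eps)\,dm+C\Lambda(2B),
\]
because $c\nu-c'\nu'\le2(\nu-\nu')^++C_0\eps\nub$.
By Lemma~\ref{lem-const}, replacing $c$ and $c'$ by $\Phi$ and $\Psi$ changes the left-hand side by at most
$C\theta m(B)$. The other three terms on the left-hand side of \eqref{eq-id} are $O(\Lambda(2B))$, and its
right-hand side is $\int\eta\vartheta\,dm+O(\Lambda(2B))$. Consequently,
\[
\theta_0\,m(B)\le\int\eta(\vartheta-2f-C_0\eps)\,dm\le C\theta\,m(B)+C\Lambda(2B),
\]
with $C$ independent of $\theta$ and $n$. For small $\theta$ and large $n$ this contradicts
Lemma~\ref{lem-balls}\,(a). Thus \eqref{eq-theta} holds.

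Now take $\eta=1$ in \eqref{eq-id}. By \eqref{eq-C0}, \eqref{eq-ER} and \eqref{eq-theta},
\[
\int_\Om E\dmu\le2(\nu-\nu')^+(\Om)+C_0\eps\,\nub(\Om)+C\eps\int_{\{w\le b+4\}}g^p\dmu,
\]
where $C$ is the constant in \eqref{eq-ER}, which does not depend on $\eps$.
As $\eps\to0$, we have $E\to H(Du,Dv)$ a.e.\ in $\{|u-v-b|<1\}$.
Fatou's lemma gives \eqref{eq-main}.

Finally, assume that $\nu\le\nu'$. Then \eqref{eq-main} and (A3) show that $Du=Dv$ a.e.\ in $\{u>v\}$.
The functions $f_k=T_1((u-v)_+)\,\zeta(w/k)\in\Np_0(\Om)$ therefore satisfy
\[
\int|Df_k|^p\dmu\le\int|D\zeta(w/k)|^p\dmu\to0 .
\]
By \eqref{eq-Fr}, $u\le v$ a.e., and hence q.e.
\end{proof}

\section{Nonuniqueness of Green functions}\label{sect-non}

The construction below perturbs the Finsler-type metric in \cite[Example~6.1]{BBEZ} so that the
norms become strictly convex. Explicit solutions are then no longer available and we use barriers
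instead. In this section, $|\cdot|$ is the Euclidean norm.

\begin{example}[Proof of Theorem~\ref{thm-non}]\label{ex}
For $x=r\theta$ with $r>0$ and $|\theta|=1$, write covectors as $\xi=\xi_1\theta+\xi_2$ with $\xi_2\perp\theta$.
Let $N_x$ be the norm with unit ball $\{\xi:\xi_1^2+(|\xi_2|-1)_+^2\le1\}$.
It is $C^1$ for $\xi\ne0$, satisfies $\frac12|\xi|\le N_x(\xi)\le|\xi|$, and equals $|\xi_1|$ when $|\xi_2|\le|\xi_1|$.
Put $\kappa(r)=\kappa(1)$ for $r>1$ and define
\[
\|\xi\|_x^2=(1-\kappa(r))N_x(\xi)^2+\kappa(r)|\xi|^2,\qquad
\A(x,\xi)=\frac1p\nabla_\xi\|\xi\|_x^p .
\]
For $\|\cdot\|_x$-unit vectors $\xi$ and $\xi'$, the parallelogram law gives
\[
\bigl\|\tfrac12(\xi+\xi')\bigr\|_x^2\le1-\tfrac14\kappa(r)\|\xi-\xi'\|_x^2 .
\]
So $\Theta(x,\eps)\ge\kappa(r)\eps^2/8$, and $\A$ is strictly monotone and satisfies (A1) and (A2).

Let $d$ be the length metric of the dual norms. It is biLipschitz equivalent to the Euclidean
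metric. Since the norms are continuous in $x\ne0$, we have $g_f=\|\nabla f\|_x$ a.e., as in
\cite[Example~6.1]{BBEZ}. The weight $|x|^\alpha$ is $p$-admissible \cite[Corollary~15.35]{HKM}, and
$C_p(\{0\})=0$. The $p$-harmonic functions are the continuous weak solutions of
$\dvg(|x|^\alpha\A(x,\nabla z))=0$, so the comparison and convergence theorems of \cite{HKM} are at our disposal.

Let $s=\log(1/r)$ and $a=(n+\alpha-p)/(p-1)>0$. As a function of $s$, $\kappa$ is integrable over
$(0,\infty)$, tends to $0$, and satisfies $\partial_s\kappa=o(\kappa)$ as $s\to\infty$.
If $z$ is $C^2$ and $|\nabla_\theta z|<|\partial_sz|$, then $\dvg(|x|^\alpha\A(x,\nabla z))$ is a positive multiple of
\[
\mathcal{L}z=\partial_s(e^{-a(p-1)s}P^{p-2}\partial_sz)
+\kappa\dvg_\theta(e^{-a(p-1)s}P^{p-2}\nabla_\theta z),
\]
where $P^2=(\partial_sz)^2+\kappa|\nabla_\theta z|^2$.
In particular, $v=e^{as}-1$ is $p$-harmonic in the punctured unit ball. It is a singular function in the
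unit ball $\Om$, by \cite[Theorem~1.6]{BBL}.

Let $f$ be a smooth function on the unit sphere with $|\nabla_\theta f|\le\frac12$. For $K>0$, put
\[
z_\pm=e^{a(s+f(\theta)\pm y(s))},\qquad\text{where }y(s)=K\int_s^\infty\kappa .
\]
For large $s$ we have $|\nabla_\theta z_\pm|<|\partial_sz_\pm|$. Moreover, $P=az_\pm Q$ with
$Q^2=(1\mp K\kappa)^2+\kappa|\nabla_\theta f|^2$. Here $Q\to1$, $\nabla_\theta Q\to0$ and $\partial_sQ=o(\kappa)$ as $s\to\infty$,
uniformly in $\theta$. Hence
\[
\mathcal{L}z_\pm=a^{p-1}e^{a(p-1)(f\pm y)}\kappa\,
\bigl(\mp a(p-1)K+a(p-1)|\nabla_\theta f|^2+\Delta_\theta f+o(1)\bigr).
\]
We can thus fix $K$ and $s_0\ge1$ so that $z_+$ is a supersolution and $z_-$ is a subsolution in $\{s>s_0\}$.

For $T>s_0$, let $u_T$ be $p$-harmonic in the annulus $\{0<s<T\}$, with boundary values $0$ at $s=0$ and
$e^{a(T+f(\theta))}$ at $s=T$. Comparison with multiples of $v$ shows that $u_T\simeq v$, uniformly in $T$.
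At $s=T$ we have $z_-\le u_T\le z_+$. A second comparison therefore gives
\[
z_--C\le u_T\le z_++C\quad\text{in }\{s_0<s<T\},
\]
with $C$ independent of $T$. Along a sequence $T\to\infty$, the functions $u_T$ converge locally uniformly to a
function $u$ which is $p$-harmonic in $\Om\setm\{0\}$ and satisfies
\[
u\simeq v\quad\text{and}\quad\lim_{r\to0}r^au(r\theta)=e^{af(\theta)} .
\]
Set $u(0)=\infty$. A function which is $p$-harmonic in $\Om\setm\{0\}$ and comparable to a singular function is
itself singular \cite[Theorem~1.4]{BBL}. So by (G1), a multiple of $u$ is a Green function.
Two functions $f$ whose difference is nonconstant give different Green functions, and there are
therefore uncountably many.

It remains to check that each of these Green functions $u$ is a renormalized solution with $\nu=\delta_0$.
We have $T_ku\in\Np_0(\Om)$ for all $k$. Let $\sigma=\A(x,\nabla u)$.
By (G1), $u\simeq v$ and H\"older's inequality on dyadic annuli, $\sigma\in L^q(\Om,\mu)$ for all
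$1\le q<(n+\alpha)/(n+\alpha-1)$.
Let $\varphi$ be a test function, either as in Definition~\ref{def-ren} or, when $\alpha=0$, as in \cite{DMOP}.
Then $\psi=\varphi-\varphi_1(0)T_1u$ coincides with $\varphi_1-\varphi_1(0)$ near $0$, and $|\sigma||\nabla\psi|\in L^1(\Om,\mu)$.
For $t>0$, the function $\psi-T_t\psi\in\Np_0(\Om)$ vanishes near $0$, so
$\int\sigma\cdot\nabla(\psi-T_t\psi)\dmu=0$. Letting $t\to0$ and using (G1), we obtain
\[
\int_\Om\sigma\cdot\nabla\varphi\dmu=\varphi_1(0)\int_{\{u<1\}}g_u^p\dmu=\varphi_1(0),
\]
which is \eqref{eq-ren} for $\nu=\delta_0$.
\end{example}

\end{document}
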